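# Almost-linear approximate multicut covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many edges of an undirected graph must be kept so that every separation problem on a given set of terminals has a nearly optimal solution among them. Let $k$ be the total degree of the terminals. For every fixed $\varepsilon>0$ we show that one set of $k^{1+o(1)}$ edges contains a $(1+\varepsilon)$-approximate multiway cut for every partition of the terminals, and a $(1+\varepsilon)$-approximate multicut for every set of terminal pairs. Contracting the other edges gives an approximate multicut-mimicking network of almost linear size. To our knowledge, the best previous bounds were $k^{O(\log k)}$ in general and $O(k^3)$ for two-way cuts, both inherited from the exact problem. The factor $k^{o(1)}$ cannot be made polylogarithmic: some graphs require $k\cdot2^{\Omega(\sqrt{\log k})}$ edges, even for two-way cuts and constant $\varepsilon$. For two-way cuts, our construction runs in randomized polynomial time.

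## 1 Introduction

Compressing a graph while preserving the cuts between a few terminals is a basic task in approximation algorithms (Moitra, 2009; Chuzhoy, 2012), kernelization (Kratsch and Wahlström, 2020) and dynamic graph algorithms (Chalermsook et al., 2021). A strong form of compression is a *covering set*: a small set of edges of the original graph from which all the required cuts can be assembled. Wahlström (2022) showed that quasipolynomially many edges cover all minimum multicuts, and left open whether polynomially many suffice. We settle the $(1+\varepsilon)$-approximate form of this question, with the optimal exponent.

Let $G=(V,E)$ be a finite undirected multigraph with terminals $T\subseteq V$ and *terminal capacity* $k=\sum_{t\in T}\deg(t)$. Parallel edges are counted separately. A *labeling* is a map $x:V\to\{0,1,2,\dots\}$, and $\partial x$ is the set of edges whose ends have different labels.

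**Definition 1.1.** A set $F\subseteq E$ is an *$\varepsilon$-cover* if for every labeling $x$ there is a labeling $y$ with
$$
y|_T=x|_T,\qquad \partial y\subseteq F,\qquad |\partial y|\le(1+\varepsilon)|\partial x|.
$$
It is a *binary $\varepsilon$-cover* if the same holds for labelings with values in $\{0,1\}$.

Every $\varepsilon$-cover is a binary one, since additional labels can be replaced by $0$. Given any $A\subseteq E$, label the components of $G-A$ distinctly. This shows that an $\varepsilon$-cover contains at most $(1+\varepsilon)|A|$ edges whose removal separates every terminal pair separated by $A$. Hence one cover serves all multiway cut and multicut problems on $T$.

**Example 1.1.** Consider a triangle on three terminals, and a star whose center is joined to each of three terminals by two edges. In both graphs every minimum two-way terminal cut has size $2$, and both route the same multicommodity demands. However, separating all three terminals costs $3$ in the triangle and $4$ in the star. So preserving two-way cuts or flows, even exactly, does not preserve multiway cuts within a factor $1+\varepsilon$.

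Our approach is to decompose the graph into expanders at many scales, and to select a scale at which the entropy of the decomposition grows slowly. There, a typical piece consists mostly of a few highly connected clusters. A labeling that cuts few edges is nearly constant on each cluster, and the cluster labels nearly determine the labels on a suitably trimmed boundary of the piece. It therefore suffices to keep one optimal solution for each equality pattern of the cluster labels.

### 1.1 Main results: Theory

Logarithms are to base $2$. Throughout, $\varepsilon\in(0,1]$ and
$$
\ell=\log\log k,\qquad \eta=\frac{(\log\ell)^2}{\varepsilon\,\ell}.
$$

**Theorem 1.1 (Upper bound).** *There are absolute constants $C,k_0$ such that, if $k\ge k_0$ and $\eta\le1/C$, every graph with terminal capacity $k$ has an $\varepsilon$-cover with at most $k^{1+C\eta}$ edges.*

For fixed $\varepsilon$ the bound is $k^{1+o(1)}$. Contracting the edges outside the cover gives a minor with $k^{1+o(1)}$ edges in which all terminal multiway cut and multicut values are preserved within a factor $1+\varepsilon$. The theorem extends to real capacities $w(e)\ge1$, with $k$ the total capacity at the terminals: replace each edge $e$ by $\lceil w(e)/\varepsilon\rceil$ parallel edges.

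Approximation is essential, since exact covers can require $\Omega(k^2)$ edges already for two-way cuts in a grid (He et al., 2021). The next result shows that a superpolylogarithmic overhead is also necessary.

**Theorem 1.2 (Lower bound).** *For infinitely many $k$ there is a graph with $k$ terminals of degree one in which every binary $\frac1{200}$-cover has at least $k\cdot2^{\Omega(\sqrt{\log k})}$ edges.*

### 1.2 Implementation

Theorem 1.1 is an existence result, as its proof solves multiway cut instances exactly. For two labels, the construction can be made efficient.

**Theorem 1.3 (Two-way cuts).** *Under the assumptions of Theorem 1.1, a binary $\varepsilon$-cover with at most $k^{1+C\eta}$ edges can be computed in randomized polynomial time.*

### 1.3 Related work

Mimicking networks go back to Hagerup et al. (1998), and approximate vertex sparsifiers to Moitra (2009). Chuzhoy (2012) measured size in terms of the terminal capacity and obtained constant-factor cut sparsifiers of size $O(k^3)$. Kratsch and Wahlström (2020) found exact covers of size $O(k^3)$ for two-way cuts, and of size $O(k^{s+1})$ for partitions into $s$ parts. Combined with isolating cuts (Dahlhaus et al., 1994), the first of these approximates all multiway cuts within a factor $2$. For arbitrary partitions, Wahlström (2022) proved the exact bound $k^{O(\log k)}$, and Eiben et al. (2026) obtained the same bound for vertex multicuts. For small $\varepsilon$ in general graphs, we know of no earlier bounds better than these exact ones.

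Chalermsook et al. (2021) highlight the problem of finding $(1+\varepsilon)$-approximate cut sparsifiers of size nearly linear in $|T|$, for arbitrary capacities. Chen and Tan (2024) solved it for planar graphs. They also showed that sparsifiers obtained by contraction can require $|T|^{\tilde\Omega(1/\varepsilon)}$ vertices. Thus $k$ cannot be replaced by $|T|$ in Theorem 1.1.

Several of our tools are known. Trimming a set by a minimum cut follows Andersen and Lang (2008) and Saranurak and Wang (2019). Lemma A.3 is a well-linked decomposition as used by Chuzhoy (2012). Passing from average to uniform guarantees by multiplicative weights is as in Räcke (2008). Averaging entropy increments over scales is familiar from fractal geometry (Hochman and Shmerkin, 2012). Lemma C.1 is a variant of the flow–cut bounds behind the expander decompositions of Bansal et al. (2026) and Anand (2026). The new step is Theorem 2.1, which combines scale selection and trimming to reduce all boundary conditions of a piece to a short list.

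## 2 Theory

Section 2.1 describes one round of the construction, and Section 2.2 combines the rounds. The proofs are in Appendix A, and Theorem 1.2 is proved in Appendix B.

We delete loops, isolated terminals and components without terminals, none of which affects covers. For $X\subseteq V$, let $E(X)$ be the set of edges inside $X$ and $\delta X$ the set of edges leaving $X$. For $v\in X$, let $d_X(v)$ be the number of edges of $\delta X$ at $v$. The edges between disjoint sets $S,S'$ are denoted $E(S,S')$. Functions on vertices or edges are extended to sets by summation.

### 2.1 Multiscale procedure

We build covers from local objects whose error is linear in the cut being approximated.

**Definition 2.1.** Let $X\subseteq V\setminus T$. A *scheme* for $X$ is a pair $(F,c)$, with $\delta X\subseteq F\subseteq E$ and $c:E\to[0,\infty)$, with the following property. For every labeling $x$ of $V$ there is a labeling $y$ of $G[X]$ such that $\partial y\subseteq F$ and
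$$
|\partial y|+\sum_{v\in X}d_X(v)\,\mathbf 1\{y(v)\ne x(v)\}\le|\partial x\cap E(X)|+c(\partial x).\tag{1}
$$

Fix a strictly positive probability vector $\nu$ on $E$. We first make the average error $\langle\nu,c\rangle=\sum_e\nu(e)c(e)$ small. Put $\pi(v)=\sum_{e\ni v}\nu(e)$, so that $\pi>0$ and $\pi(V)=2$.

Let $Y\subseteq V\setminus T$ be the nonempty set of vertices not yet handled, and let $p=\pi/\pi(Y)$ on $Y$. Call $Q\subseteq Y$ *$\lambda$-expanding* if
$$
|E(S,Q\setminus S)|\ge\lambda\min\{p(S),p(Q\setminus S)\}\qquad\text{for all }S\subseteq Q.
$$
For a partition $\mathcal P$ of $Y$, let $\operatorname{cut}(\mathcal P)$ count the edges between its parts, and let $H(\mathcal P)=\sum_{P\in\mathcal P}p(P)\log(1/p(P))$.

For every $\lambda>0$, each partition $\mathcal P$ has a refinement $\mathcal P'$ into $\lambda$-expanding parts with
$$
\operatorname{cut}(\mathcal P')-\operatorname{cut}(\mathcal P)\le\Gamma\lambda\,\bigl(H(\mathcal P')-H(\mathcal P)\bigr),\tag{2}
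$$
where $\Gamma=1$. To see this, repeatedly split a part $Q$ along a set $S$ that violates expansion, with $p(S)\le p(Q)/2$. Each split cuts fewer than $\lambda p(S)$ edges and raises the entropy by at least $p(S)$. We keep $\Gamma\ge1$ as a parameter, because the algorithm of Section 3 uses a larger value.

Set $L=10\log k$. The following result handles most of $Y$.

**Theorem 2.1 (One round).** *Suppose $|\delta Y|\le B$. Let $D\ge1$, $\rho\in(0,1]$, and let $s\ge0$ be an integer. Define*
$$
J=\lceil L/D\rceil,\qquad N=2^{3sD/\rho},\qquad B'=26\,\Gamma D\,2^JB,\qquad \kappa=\frac{52\,\Gamma D}{\rho\,2^s},
$$
*and assume $2^sB'\le k^3$. Then there are a set $Y'\subseteq Y$ and a scheme $(F,c)$ for $Y\setminus Y'$ such that*
$$
\pi(Y')\le2\rho\,\pi(Y),\qquad|\delta Y'|\le B',\qquad|F|\le N^NB',
$$
$$
\max_e c(e)\le2+\kappa,\qquad\langle\nu,c\rangle\le(4\rho+\kappa)\,\pi(Y).
$$

### 2.2 Error bounds and size of the cover

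From now on, $k$ is large and $\eta$ is below a small absolute constant. In particular, $1/\varepsilon\le\ell$ and $1/\ell\le\eta$. All implied constants are absolute. Iterating Theorem 2.1 and contracting what remains gives the following.

**Theorem 2.2 (Average error).** *For every strictly positive probability vector $\nu$ on $E$ there is a scheme $(F,c)$ for $V\setminus T$ with*
$$
|F|\le k^{1+O(\eta)},\qquad\max_ec(e)\le k^{1/\ell},\qquad\langle\nu,c\rangle\le\varepsilon/4.
$$

Because $c$ is also bounded pointwise, a small number of these schemes serves all labelings.

**Theorem 2.3 (Uniform error).** *If $G$ has $m$ edges, it has an $\varepsilon$-cover with at most $k^{1+O(\eta)}\log m$ edges.*

Applying Theorem 2.3 twice removes the dependence on $m$ and proves Theorem 1.1.

## 3 Implementation

For Theorem 1.3 we restrict all labelings to $\{0,1\}$. We first reduce the graph to $O(k^3)$ edges by the exact result of Kratsch and Wahlström (2020). The optimization problems within a piece then become minimum cut and minimum cost flow problems.

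Two steps need to be changed. The refinement (2) is computed by rounding a linear program, which gives $\Gamma=O(\ell^2)$. This loss is harmless because the exponent in our size bound depends on $\Gamma$ only through $\log\Gamma$. The final contraction in Theorem 2.2 is replaced by further rounds of Theorem 2.1 with $s=0$. Appendix C gives the details.

## 4 Discussion

We have shown that, for small fixed $\varepsilon$, the worst-case size of an $\varepsilon$-cover is $k^{1+o(1)}$ and is not $k\,(\log k)^{O(1)}$. The following questions remain.

**The subpolynomial factor.** Our bounds place it between $2^{\Omega(\sqrt{\log k})}$ and $k^{O((\log\log\log k)^2/\log\log k)}$. The main loss in the upper bound comes from keeping a separate solution for every pattern of $N$ clusters.

**Efficient construction for many labels.** We do not know whether the covers of Theorem 1.1 can be found in polynomial time.

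**Exact covers and unbounded capacities.** Our results do not decide whether exact multicut covers have polynomial size. Nor do they settle the problem of Chalermsook et al. (2021), which allows arbitrary capacities and sparsifiers that are not contractions.

## Appendix A. Proofs of Section 2

We begin with three auxiliary results.

**Lemma A.1.** *If $(F_i,c_i)$ are schemes for disjoint sets $X_i$, then $(\bigcup_iF_i,\sum_ic_i)$ is a scheme for $\bigcup_iX_i$. If $(F,c)$ is a scheme for $V\setminus T$, then for every labeling $x$ there is a labeling $y$ with*
$$
y|_T=x|_T,\qquad\partial y\subseteq F\cup E(T),\qquad|\partial y|\le|\partial x|+c(\partial x).
$$

*Proof.* Apply each scheme to the same labeling $x$, and let $y$ be the union of the resulting labelings. An edge $uv$ between two different sets $X_i$ belongs to $\bigcup_iF_i$ and satisfies
$$
\mathbf 1\{y(u)\ne y(v)\}\le\mathbf 1\{x(u)\ne x(v)\}+\mathbf 1\{y(u)\ne x(u)\}+\mathbf 1\{y(v)\ne x(v)\}.
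$$
The last two terms are exactly the contribution of $uv$ to the boundary sums in (1). Adding the inequalities (1) therefore proves the first claim. For the second, put $y=x$ on $T$ and apply the same inequality to the edges leaving $T$. ∎

**Lemma A.2.** *Let $P\subseteq Y$, $b>0$ and $N\ge1$. Let $Q_1,\dots,Q_a\subseteq P$ be disjoint $\lambda$-expanding sets, with $a\le N$ and union $U$. Then there are sets $Z\subseteq X\subseteq P$ and a scheme $(F,c)$ for $X$ such that*
$$
|\delta X|\le|\delta P|,\qquad p(U\setminus X)\le\frac{|\delta P|}b,\qquad p(U\cap Z)\le\frac{|\delta P|}b,\qquad|F|\le(1+N^N)|\delta P|.
$$
*Moreover, $c$ vanishes outside $E(P)$, and*
$$
c(e)\le2\cdot\mathbf 1\{e\text{ has an end in }Z\}+4b/\lambda.
$$

*Proof.* If $a=0$, take $X=Z=F=\emptyset$ and $c=0$. Assume $a\ge1$.

*Trimming.* Choose $X\subseteq P$ minimizing $|\delta X|+b\,p(U\setminus X)$. Comparison with $P$ gives the first two inequalities. For $S\subseteq X$ we have
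$$
|\delta(X\setminus S)|=|\delta X|-d_X(S)+|E(S,X\setminus S)|,
$$
so comparison with $X\setminus S$ gives
$$
d_X(S)\le|E(S,X\setminus S)|+b\,p(S\cap U).
$$
By the max-flow min-cut theorem there is a flow in $G[X]$, with at most one unit on each edge, in which each $v\in X$ supplies $d_X(v)$, each $u\in X\cap U$ absorbs at most $b\,p(u)$, and no other vertex absorbs anything. Let $f(e)\in[0,1]$ be the amount on $e$, with $f=0$ outside $E(X)$. Choose the flow to minimize $\sum_ef(e)$. It then decomposes into paths, some possibly of length zero.

Let $Z$ consist of $X\setminus U$ and of the vertices $u\in X\cap U$ that absorb exactly $b\,p(u)$. The total supply is $|\delta X|$, which gives the third inequality. Every edge with positive flow has its tail in $Z$. Otherwise, a small part of a path through that edge could be absorbed at the tail, reducing $\sum_ef(e)$. Hence
$$
c=2f+\frac{4b}\lambda\,\mathbf 1_{E(P)}
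$$
satisfies the stated bound.

*The list of solutions.* Let $w(v,i)$ be the total weight of the paths from $v$ that end in $Q_i$, so that $\sum_iw(v,i)=d_X(v)$. For a tuple of labels $\sigma=(\sigma_1,\dots,\sigma_a)$ and a labeling $z$ of $G[X]$, put
$$
\Phi_\sigma(z)=\sum_{v\in X}\sum_{i=1}^aw(v,i)\,\mathbf 1\{z(v)\ne\sigma_i\}.
$$
Let $z_\sigma$ minimize $|\partial z|+\Phi_\sigma(z)$. Comparison with a constant labeling gives $|\partial z_\sigma|\le|\delta X|$. The problem is invariant under permutations of the labels. We may therefore choose the minimizers so that $\partial z_\sigma$ depends only on which coordinates of $\sigma$ are equal. There are at most $N^N$ such patterns, so
$$
F=\delta X\cup\bigcup_\sigma\partial z_\sigma
$$
has the stated size.

*Verification of (1).* Given $x$, let $\sigma_i$ be a label of largest $p$-weight in $Q_i$. Every other label class $S\subseteq Q_i$ has $p(S)\le p(Q_i\setminus S)$, and hence $\lambda p(S)\le|E(S,Q_i\setminus S)|$. Summing over these classes yields
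$$
p(\{u\in Q_i:x(u)\ne\sigma_i\})\le\frac2\lambda\,|\partial x\cap E(Q_i)|.\tag{3}
$$
Consider a flow path from $v$ to $u\in Q_i$ with $x(v)\ne\sigma_i$. Either the path contains an edge of $\partial x$, or $x(u)\ne\sigma_i$. By (3) and the absorption bound,
$$
\Phi_\sigma(x|_X)\le f(\partial x)+\frac{2b}\lambda\,|\partial x\cap E(P)|=\tfrac12\,c(\partial x).
$$
Take $y=z_\sigma$. The triangle inequality and the optimality of $y$ give
$$
\begin{aligned}
|\partial y|+\sum_{v\in X}d_X(v)\mathbf 1\{y(v)\ne x(v)\}
&\le|\partial y|+\Phi_\sigma(y)+\Phi_\sigma(x|_X)\\
&\le|\partial x\cap E(X)|+2\Phi_\sigma(x|_X),
\end{aligned}
$$
which proves (1). ∎

**Lemma A.3.** *For $\gamma\in(0,1]$, every $Y\subseteq V\setminus T$ has a scheme $(F,c)$ with $|F|\le|\delta Y|^{1+\gamma}$ and $c\le(16/\gamma)\mathbf 1_{E(Y)}$.*

*Proof.* Choose a partition of $Y$ minimizing $\sum_P|\delta P|^{1+\gamma}$. Comparison with the trivial partition gives $\sum_P|\delta P|\le|\delta Y|^{1+\gamma}$.

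Fix a part $P$ and put $B=|\delta P|$. Let $S\subseteq P$ satisfy $0<a:=d_P(S)\le B/2$, and put $g=|E(S,P\setminus S)|$. We claim that $g\ge\gamma a/8$. Otherwise $a+g\le3B/4$ and $B-a+g\le B$. Since $1-(3/4)^\gamma\ge\gamma/4$, we obtain
$$
(a+g)^{1+\gamma}+(B-a+g)^{1+\gamma}\le B^\gamma\bigl(B+2g-\gamma a/4\bigr)<B^{1+\gamma}.
$$
Splitting $P$ along $S$ would then contradict minimality.

Given $x$, assign to all of $P$ a label of largest $d_P$-weight. Every other label class has $d_P$-weight at most $B/2$. By the claim, these classes have total weight at most $(16/\gamma)|\partial x\cap E(P)|$. Thus $(\delta P,(16/\gamma)\mathbf 1_{E(P)})$ is a scheme for $P$, and Lemma A.1 finishes the proof. ∎

We now prove the theorems.

**Proof of Theorem 2.1.** Put $\lambda_j=2^jB$ and $\mathcal P_0=\{Y\}$. For $j=1,\dots,J+s$, let $\mathcal P_j$ be a refinement of $\mathcal P_{j-1}$ into $\lambda_j$-expanding parts that satisfies (2). Write $H_j=H(\mathcal P_j)$ and
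$$
a_j=\sum_{i=1}^j2^{i-j}(H_i-H_{i-1}).
$$
Summing (2) gives $\operatorname{cut}(\mathcal P_j)\le\Gamma\lambda_ja_j\le\Gamma\lambda_jH_j$.

*The total entropy.* Every component of $G$ contains a terminal, so each part of $\mathcal P_j$ has a nonempty boundary. Also $\Gamma\lambda_j\le2^sB'\le k^3$. Therefore
$$
2^{H_j}\le|\mathcal P_j|\le|\delta Y|+2\operatorname{cut}(\mathcal P_j)\le k^3(1+2H_j)\le4k^3\,2^{H_j/2}.
$$
It follows that $H_j\le6\log k+4\le L$.

*Choice of scale.* The sequence $H_j$ is nondecreasing, so
$$
\sum_{j=1}^Ja_j\le2L\le2DJ,\qquad\sum_{j=1}^J(H_{j+s}-H_j)\le sL\le sDJ.
$$
By Markov's inequality, some $j\in\{1,\dots,J\}$ satisfies both $a_j\le6D$ and $H_{j+s}-H_j\le3sD$. For this $j$,
$$
\sum_{P\in\mathcal P_j}|\delta P|\le B+12\,\Gamma D\lambda_j\le\beta:=13\,\Gamma D\lambda_j\le B'/2.\tag{4}
$$
For $Q\in\mathcal P_{j+s}$, let $P(Q)$ be the part of $\mathcal P_j$ containing it. Call $Q$ *heavy* if $p(Q)\ge p(P(Q))/N$, and *light* otherwise. Each $P\in\mathcal P_j$ contains at most $N$ heavy parts. If $s=0$, no part is light. If $s\ge1$, then
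$$
\sum_Qp(Q)\log\frac{p(P(Q))}{p(Q)}=H_{j+s}-H_j\le\rho\log N.
$$
In either case, the light parts have total $p$-weight at most $\rho$.

*The scheme.* Apply Lemma A.2 to each $P\in\mathcal P_j$ and its heavy parts, with $\lambda=\lambda_{j+s}$ and $b=\beta/\rho$. Note that $4b/\lambda=\kappa$. Denote the resulting sets by $Z_P\subseteq X_P$, and put
$$
Y'=\bigcup_P(P\setminus X_P),\qquad Z=\bigcup_PZ_P.
$$
By Lemma A.2 and (4), each of $Y'$ and $Z$ has $p$-weight at most $\rho+\beta/b=2\rho$. Furthermore,
$$
|\delta Y'|\le\sum_P\bigl(|\delta P|+|\delta X_P|\bigr)\le2\beta\le B'.
$$
Lemma A.1 gives a scheme $(F,c)$ for $Y\setminus Y'$ with $|F|\le(1+N^N)\beta\le N^NB'$. The sets $E(P)$ are disjoint, so $c\le2+\kappa$. The edges with an end in $Z$ have $\nu$-weight at most $\pi(Z)$, and $\nu(E(Y))\le\pi(Y)$. Hence
$$
\langle\nu,c\rangle\le2\pi(Z)+\kappa\,\pi(Y)\le(4\rho+\kappa)\,\pi(Y).\qquad∎
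$$

**Proof of Theorem 2.2.** For later use we allow any $\Gamma$ with $1\le\Gamma=O(\ell^2)$. Set
$$
\rho=\frac\varepsilon{100},\qquad s=\Bigl\lceil\log\frac{52\,\Gamma\ell}{\rho^2}\Bigr\rceil,\qquad D=\frac{\rho\,\ell}{6s}.
$$
Since $1/\varepsilon\le\ell$, we have $s=O(\log\ell)$. Since $\eta$ is small, $1\le D\le\ell$. Consequently
$$
\kappa\le\rho,\qquad N=\sqrt{\log k},\qquad N^N\le k^{1/\ell}.
$$
Start with $Y=V\setminus T$ and $B=k$. Apply Theorem 2.1 for $r=\lceil5\log\ell\rceil$ rounds, each time replacing $(Y,B)$ by $(Y',B')$, and stop early if $Y$ is empty. One round multiplies $B$ by at most
$$
52\,\Gamma D\,k^{10/D}=k^{O(\log\ell/(\varepsilon\ell))}.
$$
Thus $B\le k^{1+O(\eta)}$ throughout, and the hypothesis $2^sB'\le k^3$ holds in every round.

Each round at least halves $\pi(Y)$. Let $Y^*$ be the final set. By Lemma A.1, we obtain a scheme $(F,c)$ for $(V\setminus T)\setminus Y^*$ with
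$$
|F|\le k^{1+O(\eta)},\qquad c\le3r,\qquad\langle\nu,c\rangle\le5\rho\cdot4=\varepsilon/5,\tag{5}
$$
while
$$
|\delta Y^*|\le k^{1+O(\eta)},\qquad\pi(Y^*)\le2\ell^{-5}.\tag{6}
$$
Apply Lemma A.3 to $Y^*$ with $\gamma=1/\ell$. This adds $k^{1+O(\eta)}$ edges to $F$. It adds at most $16\ell$ to $\max_e c(e)$, and at most $32\ell^{-4}\le\varepsilon/20$ to $\langle\nu,c\rangle$. As $3r+16\ell\le k^{1/\ell}$, the theorem follows. ∎

**Proof of Theorem 2.3.** Put $W=k^{1/\ell}$ and $R=\lceil6W\ln m/\varepsilon\rceil$. Start with weights $w(e)=1$. In step $i=1,\dots,R$, let $\nu_i$ be the probability vector proportional to $\lceil m\,w(e)/w(E)\rceil$. These integers sum to at most $2m$, so
$$
\nu_i(e)\ge\max\Bigl\{\frac1{2m},\frac{w(e)}{2w(E)}\Bigr\}.\tag{7}
$$
Let $(F_i,c_i)$ be the scheme of Theorem 2.2 for $\nu_i$, and multiply each $w(e)$ by $1+c_i(e)/W$.

By (7), each step multiplies $w(E)$ by at most $1+\varepsilon/(2W)$. Since $1+u\ge2^u$ on $[0,1]$, at the end every edge satisfies
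$$
2^{\sum_ic_i(e)/W}\le w(e)\le m\exp\Bigl(\frac{\varepsilon R}{2W}\Bigr).
$$
Hence $\sum_ic_i(e)\le(\tfrac16+\tfrac12)\varepsilon R/\ln2\le\varepsilon R$.

For any labeling $x$, summing over $e\in\partial x$ shows that $c_i(\partial x)\le\varepsilon|\partial x|$ for some $i$. By Lemma A.1, $E(T)\cup\bigcup_iF_i$ is an $\varepsilon$-cover. Its size is at most $k+Rk^{1+O(\eta)}\le k^{1+O(\eta)}\log m$. ∎

**Proof of Theorem 1.1.** Covers compose. Given an $\varepsilon$-cover $F$, add to it all edges incident to terminals, and contract the remaining edges. The resulting graph $G'$ has the same terminals and terminal capacity, and at most $|F|+k$ edges. Every labeling $y$ with $\partial y\subseteq F$ is a labeling of $G'$, and every labeling of $G'$ lifts to $G$ with the same cut edges. So an $\varepsilon'$-cover of $G'$ is a cover of $G$ with approximation factor $(1+\varepsilon)(1+\varepsilon')$.

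The terminals have at most $k^k$ partitions. Each has an optimal labeling that cuts at most $k$ edges, because all nonterminals may be given one label. Hence there is a $0$-cover with at most $k^{k+1}$ edges, and we may assume $\log m=O(k\log k)$.

Theorem 2.3 with $\varepsilon/3$ now gives a cover with at most $k^4$ edges. After contraction, a second application with $\varepsilon/3$ gives $k^{1+O(\eta)}$ edges. Finally, $(1+\varepsilon/3)^2\le1+\varepsilon$. ∎

## Appendix B. Proof of the lower bound

Let $\varepsilon=1/200$, let $d$ be large, and put $t=\lfloor e^{d/8}\rfloor$ and $M=16t$. By Hoeffding's inequality, at most a fraction $e^{-d/8}$ of $\{\pm1\}^d$ lies at Hamming distance less than $d/4$ from a given point. A greedy choice therefore gives a set $\Theta\subseteq\{\pm1\}^d$ of $t$ vectors with pairwise distances at least $d/4$.

*The graph.* On $\mathbb Z\times\mathbb Z^d$, join $(z,y)$ to $(z+1,y)$ by $d$ parallel *vertical* edges. For each $j\le d$, also join $(z,y)$ to $(z+1,y+e_j)$ and to $(z-1,y+e_j)$. Let
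$$
\Lambda=\{-dM-1,\dots,dM+1\}\times\{1,\dots,M\}^d.
$$
The graph $G$ consists of the edges with an end in $\Lambda$, where each edge end outside $\Lambda$ becomes a separate terminal. Lattice vertices have degree $6d$, and at most $8d^2M^d$ vertices of $\Lambda$ have a neighbor outside it. Thus
$$
M^d\le k\le48d^3M^d.\tag{8}
$$

*Nearly optimal cuts.* Let $F$ be a binary $\varepsilon$-cover, and fix $\theta\in\Theta$. Consider the labeling $h(z,y)=\mathbf 1\{z>\langle\theta,y\rangle\}$. It cuts $d$ vertical edges in each column $\mathbb Z\times\{y\}$. Between the columns $y$ and $y+e_j$, it cuts no edge of direction $(\theta_j,e_j)$ and two of direction $(-\theta_j,e_j)$. So it cuts at most $5dM^d$ edges of $G$.

Let $x$ be the labeling that $F$ provides for $h$, extended by $h$ outside $\Lambda$. The lattice edges decompose into doubly infinite straight paths. Along each path, $h$ is monotone and differs from $x$ at finitely many points. Hence $x$ changes value at least as often as $h$ on each path, and the total excess is at most $5\varepsilon dM^d$.

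Call a column *clean* if $x$ changes exactly once along it. A column that is not clean contributes excess at least $2d$. Let $g_j(y)$ count the edges of direction $(\theta_j,e_j)$ between the columns $y$ and $y+e_j$ that $x$ cuts. All of these count towards the excess. Therefore
$$
\#\{\text{columns that are not clean}\}\le\tfrac52\varepsilon M^d,\qquad\sum_{j,y}g_j(y)\le5\varepsilon dM^d.\tag{9}
$$
Define
$$
q(y)=\sum_z\bigl(x(z,y)-h(z,y)\bigr),\qquad\varphi_\theta(y)=\langle\theta,y\rangle-q(y).
$$
In a clean column, $x(z,y)=\mathbf 1\{z>\varphi_\theta(y)\}$. Since $h$ is invariant under translation by $(\theta_j,e_j)$, we have $|q(y+e_j)-q(y)|\le g_j(y)$.

For $y\in\{1,\dots,M\}^d$, call $(y,j)$ *regular* if $\sum_{u=0}^{r-1}g_j(y+ue_j)<r$ for all $r\ge1$. A regular pair satisfies
$$
\theta_j\bigl(\varphi_\theta(y+re_j)-\varphi_\theta(y)\bigr)>0\qquad\text{for all }r\ge1.\tag{10}
$$
The number of irregular pairs is at most $\sum_{j,y}g_j(y)$. Indeed, scan each line in direction $e_j$. At the first irregular point not yet covered, select an interval that witnesses its irregularity, and continue beyond that interval. The selected intervals are disjoint, and each has $g_j$-weight at least its length.

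Call $y\in\{1,\dots,M\}^d$ *good* if its column is clean and $(y,j)$ is irregular for at most $d/16$ indices $j$. By (9), at most $82.5\,\varepsilon M^d\le M^d/2$ points are not good. So
$$
A_\theta=\{(\varphi_\theta(y),y):y\text{ good}\}
$$
has at least $M^d/2$ elements. For each $(z,y)\in A_\theta$, the $d$ edges from $(z,y)$ to $(z+1,y)$ belong to $G$ and are cut by $x$. They therefore lie in $F$.

*Different cuts share few edges.* Let $\theta\ne\theta'$ and $(z,y)\in A_\theta\cap A_{\theta'}$. For at least $d/8$ indices $j$, we have $\theta_j\ne\theta'_j$ and $(y,j)$ is regular for both vectors. For such $j$, (10) shows that $y$ is the last point on its line in direction $e_j$ at which $\varphi_\theta=\varphi_{\theta'}$. Each of the $dM^{d-1}$ axis-parallel lines through $\{1,\dots,M\}^d$ has at most one such point. Hence $|A_\theta\cap A_{\theta'}|\le8M^{d-1}$.

By inclusion–exclusion,
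$$
|F|\ge d\,\Bigl|\bigcup_{\theta\in\Theta}A_\theta\Bigr|\ge d\Bigl(\frac{tM^d}2-4t^2M^{d-1}\Bigr)=\frac{d\,tM^d}4.
$$
By (8), $|F|/k\ge t/(192d^2)=2^{\Omega(d)}$ and $\log k=O(d^2)$. This proves Theorem 1.2. ∎

## Appendix C. Details of the implementation

The next lemma uses the linear program of Leighton and Rao (1999) and the random partition of Călinescu et al. (2005).

**Lemma C.1.** *Let $n\ge4$, $I=\lfloor\log\log n\rfloor+1$ and $\lambda>0$. Let $Q$ be a set of at most $n$ vertices with a positive probability vector $p$. In expected polynomial time, one can either certify that $Q$ is $\lambda$-expanding, or find a partition $\mathcal R$ of $Q$ into at least two parts with $\operatorname{cut}(\mathcal R)\le128I^2\lambda H(\mathcal R)$.*

*Proof.* A single vertex is expanding, and if $G[Q]$ is disconnected we return its components. Otherwise, use linear programming to find nonnegative edge lengths on $G[Q]$, of total $1$, maximizing
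$$
\Delta=\sum_{u,v}p(u)p(v)\operatorname{dist}(u,v).
$$
Spreading the length evenly over a cut gives $\Delta\ge\min\{p(S),p(Q\setminus S)\}/|E(S,Q\setminus S)|$. Thus $\Delta\le1/\lambda$ certifies expansion. Assume $\Delta>1/\lambda$, and put $r=\Delta/4$.

*Case 1: some closed ball $K$ of radius $r$ has $p(K)\ge1/2$.* The triangle inequality gives $\sum_up(u)\operatorname{dist}(u,K)\ge r$. For $S_\tau=\{u:\operatorname{dist}(u,K)>\tau\}$ we therefore have
$$
\int_0^\infty p(S_\tau)\,d\tau\ge r,\qquad\int_0^\infty|E(S_\tau,Q\setminus S_\tau)|\,d\tau\le1.
$$
So some nonempty $S_\tau$ is cut off by at most $4\lambda p(S_\tau)$ edges. Since $p(S_\tau)\le1/2$, this bipartition has entropy at least $p(S_\tau)$, and we return it.

*Case 2: every closed ball of radius $r$ has weight less than $1/2$.* Starting from $C_0=Q$, we maintain a set of centers $C_i$ whose balls of radius $ir/I$ cover weight at least $1-i/(4I)$. For $i\le I$ this forces $|C_i|\ge2$.

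In step $i<I$, choose a radius uniformly in $[ir/I,(i+1)r/I]$ and order $C_i$ uniformly at random. Assign each vertex to the first center within that radius. The unassigned vertices form one further part.

Fix an edge of length $\omega$, and rank the centers by their distance to its nearer end. Suppose the center of rank $a$ is the first to capture an end of the edge, and captures only one end. Then the radius lies in a given interval of length at most $\omega$, and this center precedes all centers of smaller rank. This has probability at most $\omega I/(ra)$. Hence the expected number of cut edges is at most
$$
(I/r)(1+\ln|C_i|)\le8I\lambda\log|C_i|.
$$
Repeat the sampling until at most $16I\lambda\log|C_i|$ edges are cut.

Call the cluster of a center *small* if its weight is less than $|C_i|^{-1/2}$. If the small clusters have total weight at least $1/(4I)$, the partition has entropy at least $\log|C_i|/(8I)$, and we return it. Otherwise, let $C_{i+1}$ be the centers of the other clusters. This preserves the covering property and gives $|C_{i+1}|\le|C_i|^{1/2}$. If no step returned a partition, we would have $|C_I|\le n^{2^{-I}}<2$, a contradiction. ∎

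**Proof of Theorem 1.3.** We use the following result of Kratsch and Wahlström (2020; Theorem 3 of the arXiv version). Let $S_1,S_2$ be vertex sets in a digraph, and let $r$ be the size of a minimum $(S_1,S_2)$-vertex cut, where cuts may meet $S_1$ and $S_2$. In randomized polynomial time, with exponentially small failure probability, one can find $O(|S_1||S_2|r)$ vertices that contain a minimum $(A_1,A_2)$-vertex cut for all $A_1\subseteq S_1$ and $A_2\subseteq S_2$.

Split each terminal into terminals of degree one. A cover of the split graph is a cover of $G$. Apply the quoted result to the line graph, with $S_1=S_2$ the set of terminal edges. This gives a binary $0$-cover of size $O(k^3)$. After contracting as in the proof of Theorem 1.1, the graph has $O(k^3)$ vertices and $m=O(k^3)$ edges.

We now follow Appendix A with binary labelings.

*Refinements.* Apply Lemma C.1 repeatedly to the parts $Q$, with probability vector $p/p(Q)$ and parameter $\lambda p(Q)$. Splitting $Q$ by $\mathcal R$ raises the total entropy by $p(Q)H(\mathcal R)$. Hence (2) holds with $\Gamma=128I^2=O(\ell^2)$.

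*Pieces.* In Lemma A.2, the set $X$ and each $z_\sigma$ are found by a minimum cut computation, and $f$ by a minimum cost flow computation. There are at most $2^N\le2^{\sqrt{\log k}}$ tuples $\sigma$. So we reach (5) and (6) in expected polynomial time.

*The remainder.* In place of Lemma A.3, apply Theorem 2.1 to $Y^*$ in further rounds $i=1,2,\dots$, with
$$
s=0,\qquad\rho_i=2^{-i-1},\qquad D_i=\min\{2^i\ell,L\}.
$$
Here $N=1$ and $\kappa_i=O(\ell^34^i)$. Before round $i$, the remaining $\pi$-weight is at most $2\ell^{-5}2^{-i(i-1)/2}$. By (7), every vertex has weight at least $1/(2m)$, so nothing remains after $O(\sqrt{\log k})$ rounds.

Round $i$ multiplies $B$ by at most $52\,\Gamma L\,2^{L/(2^i\ell)}$. The product over all rounds is at most
$$
(52\,\Gamma L)^{O(\sqrt{\log k})}\,2^{L/\ell}=k^{O(1/\ell)}.
$$
Thus the hypothesis of Theorem 2.1 continues to hold, and these rounds add $k^{1+O(\eta)}$ edges. They add $2^{O(\sqrt{\log k})}$ to $\max_ec(e)$, which stays below $k^{1/\ell}$. Their contribution to $\langle\nu,c\rangle$ is at most
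$$
O(\ell^{-2})\sum_{i\ge1}4^i\,2^{-i(i-1)/2}=O(\ell^{-2})\le\varepsilon/20.
$$
We therefore obtain the schemes of Theorem 2.2 for the vectors $\nu_i$ used in the proof of Theorem 2.3. That proof uses $k^{o(1)}$ such vectors, each with entries of $O(\log k)$ bits. It yields a binary $\varepsilon$-cover with $k^{1+O(\eta)}$ edges in randomized polynomial time. ∎
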